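\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zhat}{\widehat{\mathbb Z}}
\renewcommand{\P}{\mathbb P}
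\newcommand{\Kbar}{\overline K}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\iter}[2]{#1^{\circ #2}}
\newcommand{\hh}[1]{\widehat h_{#1}}

\title[Linear arboreal representations]{Arboreal Galois representations are linear only for exceptional maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a rational map of degree at least $2$ over a number field $K$. We prove that an infinite backward orbit of $f$ lies in the field cut out by a continuous representation $G_K\to\GL_r(\Zhat)$, for some $r$, if and only if $f$ is conjugate to a power, signed Chebyshev or Latt\`es map. These are also the only maps whose arboreal Galois groups have finite rank. For $r=1$ the necessity is the main part of the Andrews--Petsche conjecture, recently proved by Ferraguti--Pagano and by Ji--Song--Xie. Our result is unconditional, and nothing is assumed about the representation beyond continuity. We also prove an analogue for periodic points. It shows that the torsion field of an abelian variety contains all periodic points of $f$ only if $f$ is one of the same maps.
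\end{abstract}
\maketitle

\section{Introduction and statements}\label{sec:intro}

This paper determines which arboreal Galois representations of rational maps factor through linear ones. Arboreal representations were introduced as dynamical analogues of the $\ell$-adic representations of abelian varieties \cite{BJ07,Jon13}. For maps that come from algebraic groups they are linear representations in disguise. We show that this happens in no other case.

Let $K$ be a number field, with algebraic closure $\Kbar$ and absolute Galois group $G_K$, and let $f\in K(z)$ have degree $d\geq2$. For $\alpha\in\P^1(K)$ put
\[
 f^{-\infty}(\alpha)=\bigcup_{n\geq0}f^{-n}(\alpha),\qquad
 K_n=K(f^{-n}(\alpha)),\qquad
 G(f,\alpha)=\Gal\bigl(K(f^{-\infty}(\alpha))/K\bigr).
\]
The point $\alpha$ is \emph{exceptional for $f$} when $f^{-\infty}(\alpha)$ is finite. As in \cite{FP26}, the map $f$ is \emph{exceptional} when it is $\Kbar$-conjugate to $z^{\pm d}$, to a signed Chebyshev polynomial, or to a Latt\`es map. A profinite group has \emph{finite rank} if its closed subgroups are topologically generated by boundedly many elements.

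\begin{definition}
A profinite group is \emph{linear} if it is isomorphic to a closed subgroup of $\GL_r(\Zhat)$ for some $r\geq1$. A Galois extension is \emph{linear} if its Galois group is.
\end{definition}

Every $p$-adic Lie extension is linear. So is the field generated by all division points of a finitely generated subgroup of $A(K)$, for a semiabelian variety $A/K$. The extension $\Kab/K$ is linear with $r=1$, since a countable product of finite cyclic groups embeds in $\Zhat^\times$ by Dirichlet's theorem. Here is our main theorem.

\begin{theorem}\label{thm:main}
Let $f\in K(z)$ have degree $d\geq2$, and let $\alpha\in\P^1(K)$ be nonexceptional for $f$. The following are equivalent:
\begin{enumerate}
\item[\textup{(i)}] $f^{-\infty}(\alpha)\subseteq\P^1(L)$ for some linear extension $L/K$;
\item[\textup{(ii)}] $G(f,\alpha)$ is linear;
\item[\textup{(iii)}] $G(f,\alpha)$ has finite rank;
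\item[\textup{(iv)}] $f$ is exceptional.
\end{enumerate}
\end{theorem}

In particular, the arboreal Galois group of a nonexceptional map at a nonexceptional point is never $p$-adic analytic. The proof needs no irreducibility hypothesis on the iterates, and it uses neither the $abc$ conjecture nor the Fontaine--Mazur conjecture.

Our second theorem concerns the set $\Per(f)$ of periodic points. Call $L/K$ \emph{admissible} if it is cut out by a continuous representation $(\varrho_\ell)_\ell\colon G_K\to\prod_\ell\GL_r(\Z_\ell)$ such that, for some finite set $S$, each $\varrho_\ell$ is unramified outside $S$ and the places above $\ell$. Torsion fields of semiabelian varieties are admissible, as are the fields cut out by the $\ell$-adic cohomology of a smooth projective variety.

\begin{theorem}\label{thm:periodic}
Let $f\in K(z)$ have degree $d\geq2$. There is an admissible extension $L/K$ with $\Per(f)\subseteq\P^1(L)$ if and only if $f$ is exceptional.
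\end{theorem}

\begin{corollary}
Let $f$ be nonexceptional and let $A/K$ be an abelian variety. Then infinitely many periodic points of $f$, and infinitely many points of every infinite backward orbit, lie outside $\P^1(K(A_{\tors}))$.
\end{corollary}

The corollary follows by applying the two theorems over finite extensions of $K$.

Andrews--Petsche \cite{AP20} conjectured a classification of the abelian groups $G(f,\alpha)$. Ferraguti--Ostafe--Zannier \cite{FOZ24} showed that these occur only for postcritically finite (PCF) maps. The conjecture was proved by Ferraguti--Pagano \cite{FP26}, who deduced it from the Bogomolov property of $\Kab$ for canonical heights, and by Ji--Song--Xie \cite{JSX26}, who treated virtually abelian groups in every dimension. Both proofs play a Frobenius congruence against equidistribution. They need Frobenius to be central, so that a single congruence holds on a whole Galois orbit. This fails in a general linear extension.

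We keep the principle of comparing congruences with equidistribution, and take the congruences from wild inertia. Deep inertia elements with large centralizers were used for the Weil height by Habegger \cite{Hab13}, and together with Sen's theorem by Conti, Piras and Terracini; see \cite{CPT26} and its references. Whether the preimage fields of a PCF map are wildly ramified was asked in \cite{AHM05} and \cite[Conjecture~6]{BIJ17}, and cases are treated in \cite{AHPW18,HJ22,Fei23}. We need this with an exponential rate, and prove it as an auxiliary step.

In one respect our results fall short of \cite{FP26}: they concern a whole backward orbit, or all periodic points. We do not prove that a linear extension contains only finitely many of these points, or that it has the Bogomolov property for the canonical height. Theorem~\ref{thm:small} is a partial result in that direction.

\subsection*{Structure of the proof}
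Assume (i). If $f$ is not PCF, infinitely many primes ramify, and their inertia elements move very few branches of the tree. Section~\ref{sec:pci} shows that this is incompatible with linearity. It follows that $f$ is PCF and that $G(f,\alpha)$ has finite rank.

In Section~\ref{sec:wild} we find a place at which the wild ramification of $K_n$ grows exponentially. In Section~\ref{sec:inertia} we use Sen's theorem to obtain inertia elements of any prescribed order $p^i$ which are central over a fixed number field and are congruent to the identity to a fixed precision.

The main step is in Section~\ref{sec:pcf}. Such an element acts on a sequence of small points of the Galois closure of $\iter fj$ as a deck transformation $\gamma$. Equidistribution transfers the congruence to $\gamma$. The limit measure is invariant under the \emph{geometric} monodromy group, so the congruence passes to all conjugates of $\gamma$ in that group. Only boundedly many automorphisms of a curve can satisfy it, and hence the conjugacy class of $\gamma$ is bounded independently of $j$. This produces a curve to which an iterate of $f$ lifts, with a symmetry of order $p^i$. For large $i$ this forces $f$ to be exceptional.

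Section~\ref{sec:periodic} applies the same inertia elements to periodic points.

\section{Preliminaries}\label{sec:prelim}

For a finite place $v\mid p$ of $K$ we fix an embedding $\Kbar\hookrightarrow\C_v$ and normalize $\abs p=p^{-1}$. Reduction is denoted by a tilde. The canonical height of $f$ is $\hh f$, and its canonical measure on the Berkovich line over $\C_v$ is $\mu_{f,v}$.

Let $t\colon Y\to\P^1$ be a nonconstant morphism from a smooth projective geometrically integral curve, defined over a finite extension $K'/K$. Let $y_n\in Y(\Kbar)$ be distinct points with $\hh f(t(y_n))\to0$. By \cite[Theorem~3.1]{Yua08} (see also \cite{CL06}), the uniform measures on the orbits $G_{K'}\cdot y_n$ converge weakly on $Y_{\C_v}^{\an}$ to
\begin{equation}\label{eq:measure}
 \nu=(\deg t)^{-1}\,t^*\mu_{f,v}.
\end{equation}
This measure is independent of $K'$ and gives no mass to any classical point. It is invariant under every automorphism of $Y$ that preserves $t$.

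We use the following consequence of the description of the finite quotients of affine maps \cite[Sections~3--4]{Mil06}.

\begin{lemma}\label{lem:milnor}
Let $R$ be an endomorphism of a smooth projective curve $X/\Kbar$, and let $x\colon X\to\P^1$ be nonconstant, with $x\circ R=\iter fs\circ x$ for some $s\geq1$. If $f$ is nonexceptional, then $X$ has genus zero and $R$ is not conjugate to a power map.
\end{lemma}

Indeed, $\deg R\geq2$ excludes genus at least two. In the two other excluded cases $\iter fs$, and hence $f$, has parabolic orbifold.

Let $\mathcal P$ be the postcritical set of $f$, that is, the union of the sets of critical values of its iterates. Call $\alpha$ \emph{regular} if it is neither periodic nor in $\mathcal P$. Then $f^{-\infty}(\alpha)$ is the vertex set of a regular rooted $d$-ary tree with levels $f^{-n}(\alpha)$, on which $G(f,\alpha)$ acts faithfully. Every infinite backward orbit contains a regular point: it contains a nonperiodic point $\beta$, and each critical orbit meets the infinite set $f^{-\infty}(\beta)$ in a finite set. Enlarging $K$ and replacing $\alpha$ by a point of its backward orbit replaces $G(f,\alpha)$ by a quotient of an open subgroup.

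Each $K_{n+1}/K_n$ is a compositum of splitting fields of polynomials of degree at most $d$. Thus only primes $\ell\leq d$ divide the order of $G(f,\alpha)$.

For uniform pro-$p$ groups we refer to \cite{DDMS99}. A uniform group $U$ is torsion-free and linear over $\Z_p$, and it is identified by $\log$ with a Lie lattice $\mathfrak u$. The subgroup $U^{p^k}$ consists of the $p^k$-th powers, its Frattini subgroup is $U^{p^{k+1}}$, and its cosets correspond to those of $p^k\mathfrak u$. The logarithm induces a group isomorphism
\begin{equation}\label{eq:uniform}
 U^{p^k}/U^{p^{2k}}\simeq p^k\mathfrak u/p^{2k}\mathfrak u.
\end{equation}
A saturated ideal of $\mathfrak u$ is the Lie lattice of a normal uniform subgroup.

\begin{lemma}\label{lem:groups}
Let $G$ be a profinite group whose order is divisible only by primes $\ell\leq d$.
\begin{enumerate}
\item If $G$ has finite rank, it has an open subgroup $\prod_{\ell\leq d}U_\ell$ with each $U_\ell$ uniform pro-$\ell$. In particular, $G$ is linear.
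\item If $G$ is a quotient of a linear group, it has closed normal subgroups $W\subseteq A$ such that $W$ has finite rank, $A/W$ is abelian, and $G/A$ has a finite subnormal series whose factors are products of finite simple groups of bounded order. In particular, $G/A$ has finite exponent.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A Sylow $\ell$-subgroup $S_\ell$ is finitely generated, so its Frattini subgroup $\Phi(S_\ell)$ is open in it. Choose an open normal subgroup $H$ of $G$ with $H\cap S_\ell\subseteq\Phi(S_\ell)$ for all $\ell\leq d$. By Tate's theorem \cite{Tat64}, $H$ has a normal $\ell$-complement for each $\ell$, so it is the product of its Sylow subgroups. Each of these has an open uniform subgroup. Their product is linear, and inducing a faithful representation shows that $G$ is linear.

(2) Let $H\subseteq\GL_r(\Zhat)$ be a closed subgroup mapping onto $G$. By compactness we may assume that no proper closed subgroup of $H$ does so. The kernel then lies in the Frattini subgroup of $H$, so the orders of $H$ and $G$ have the same prime divisors. The conclusion passes to quotients, so we may take $G=H$.

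For $\ell>d$, the image $G_\ell$ of $G$ in $\GL_r(\Z_\ell)$ meets the first congruence subgroup trivially, and is therefore finite. By Jordan's theorem it has an abelian normal subgroup $A_\ell$ of index at most $J=J(r)$. Let $W$ be the kernel of $G\to\prod_{\ell>d}G_\ell$, and let $A$ be the preimage of $\prod_{\ell>d}A_\ell$. Then $W$ embeds in $\prod_{\ell\leq d}\GL_r(\Z_\ell)$, the group $A/W$ is abelian, and $G/A$ embeds in a product of groups of order at most $J$. Starting from $G/A$, pass repeatedly to the intersection of all maximal open normal subgroups. Each step shrinks every nontrivial projection, so this gives a finite series of the required kind.
\end{proof}

\section{Reduction to postcritically finite maps}\label{sec:pci}

In the next two lemmas $f$ is not PCF and $\alpha$ is regular. Put $G=G(f,\alpha)$ and $B=2d-2$.

\begin{lemma}\label{lem:support}
Let $O$ be a $G$-orbit in $f^{-m}(\alpha)$. There are $n>m$ and $g\in G$ with the following property. The set of points of $X=f^{-(n-m)}(O)$ moved by $g$ is nonempty, and its image $\Sigma$ in $O$ has at most $B$ elements.
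\end{lemma}
\begin{proof}
By \cite[Theorem~5]{BIJ17}, the field generated by an infinite backward orbit of a map that is not PCF is ramified at infinitely many primes. So we can choose a place $v$ that ramifies in $K(f^{-\infty}(O))$, such that $f$ has good separable reduction at $v$ and the points of $f^{-m}(\alpha)$ have distinct reductions. Let $g$ be an inertia element at $v$ acting nontrivially on $f^{-\infty}(O)$. It fixes $O$ pointwise. Let $n$ be the first level at which it moves a point of $f^{-\infty}(O)$.

If $P\in X$ is moved by $g$, then $P$ and $gP$ are distinct, have the same image under $f$, and have the same reduction. Hence $\widetilde P$ is one of the at most $B$ critical points of $\widetilde f$. Finally, $\widetilde P$ determines the image of $P$ in $O$.
\end{proof}

The next proof is a form of the commutator trick familiar from the theory of branch groups.

\begin{lemma}\label{lem:normal}
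A closed normal subgroup $N$ of $G$ that is abelian or of finite rank has finite exponent.
\end{lemma}
\begin{proof}
It suffices to bound the sizes of the $N$-orbits on the tree. Let $O$ be a $G$-orbit in which the $N$-orbits have more than $2B$ elements, and take $g,X,\Sigma$ from Lemma~\ref{lem:support}. There is $a\in N$ with $a\Sigma\neq\Sigma$. Then $aga^{-1}$ and $g$ have different supports in $X$, so $b=aga^{-1}g^{-1}\in N$ acts nontrivially on $X$. The image $\Sigma'\subseteq O$ of its support lies in $\Sigma\cup a\Sigma$, so $1\leq\#\Sigma'\leq2B$.

If $N$ is abelian, then $\Sigma'$ is $N$-stable, a contradiction.

Suppose that $N$ has rank $s$. Take a maximal family of pairwise disjoint $G$-translates of $\Sigma'$, say $k$ of them. Every translate meets their union, and averaging over $G$ gives $\#O\leq4B^2k$. The corresponding conjugates of $b$ have disjoint supports in $X$. The permutation group they generate on $X$ is thus a product of $k$ isomorphic nontrivial cyclic groups. Hence $k\leq s$ and $\#O\leq4B^2s$.
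\end{proof}

\begin{proposition}\label{prop:reduction}
If condition \textup{(i)} of Theorem~\ref{thm:main} holds, then $f$ is PCF and $G(f,\alpha)$ has finite rank.
\end{proposition}
\begin{proof}
Take $W\subseteq A\subseteq G=G(f,\alpha)$ as in Lemma~\ref{lem:groups}(2).

Suppose that $f$ is not PCF. We use only that $W$ has finite rank, $A/W$ is abelian and $G/A$ has finite exponent. These properties pass to open subgroups and quotients, so we may assume that $\alpha$ is regular. By Lemmas~\ref{lem:normal} and~\ref{lem:groups}(1), $W$ is finite. After enlarging $K$ it is trivial. Then $A$ is abelian, and Lemma~\ref{lem:normal} shows that $G$ has finite exponent.

Choose a place of good separable reduction at which the points of $f^{-2}(\alpha)$ have distinct reductions. The reductions of the points of $f^{-\infty}(\alpha)$ lie in one finite field, so they form a finite set $E$. It satisfies $\#E\geq4$ and $\widetilde f^{-1}(E)\subseteq E$. The Riemann--Hurwitz formula gives $d\,\#E-(2d-2)\leq\#E$, that is, $\#E\leq2$. This contradiction shows that $f$ is PCF.

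We return to the original $K$ and $\alpha$. As $f$ is PCF, $K(f^{-\infty}(\alpha))/K$ is ramified at only finitely many places \cite[Theorems~3 and~8]{BIJ17}. By Hermite's theorem, applied successively to the factors of the series of $G/A$, the subgroup $A$ is open. By class field theory the abelian group $A/W$ is finitely generated. Hence $G$ has finite rank.
\end{proof}

\section{Growth of wild ramification}\label{sec:wild}

\begin{lemma}\label{lem:inseparable}
Let $f$ be PCF. There are a finite place $v$, an iterate $g$ of $f$, and a coordinate on $\P^1_{\Kbar}$ in which the reduction $\widetilde g$ is nonconstant and inseparable.
\end{lemma}

Here $\widetilde g$ may have smaller degree than $g$.

\begin{proof}
There are infinitely many cycles disjoint from $\mathcal P$. They are repelling at every archimedean place, because $f$ is PCF. By the product formula, each is attracting at some finite place. No critical orbit converges to such a cycle, since a finite orbit would have to land on it.

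At a place of good reduction and residue characteristic greater than $d$, the residue discs of an attracting cycle lie in its basin, and one of them contains a critical point. So only finitely many places of $K$ occur above. Passing to Galois conjugates, we find a place $v$ such that infinitely many cycles disjoint from $\mathcal P$ are attracting in $\C_v$.

Rivera-Letelier proved that the immediate basin of an attracting cycle over $\C_v$ is either a cycle of rational open discs or of Cantor type, and that only finitely many cycles have a basin of Cantor type \cite[Th\'eor\`eme~2 and Section~4.1]{RL03}. We therefore obtain an iterate $g$ and a coordinate in which $g$ maps the open unit disc onto itself, with $g(0)=0$ and $0<\abs{g'(0)}<1$, and has no critical point there. Then $\abs{g'}=\abs{g'(0)}$ on the disc. Hence $\widetilde g$ is nonconstant and has zero derivative.
\end{proof}

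\begin{proposition}\label{prop:wild}
Let $f$ be PCF and let $\alpha$ be regular. There are a place $v\mid p$ and a constant $c>0$ such that, for all large $n$, the wild inertia group of $K_n/K$ at $v$ has order at least $p^{cn}$.
\end{proposition}
\begin{proof}
We may enlarge $K$. Take $v$, $g$ and the coordinate from Lemma~\ref{lem:inseparable}, and write $\widetilde g=\phi(z^q)$, with $\phi$ separable and $q>1$ a power of $p$. Put $\mathcal T=f^{-\infty}(\alpha)$. It suffices to find, for large $k$, points $x_k,y_k\in\mathcal T$ of level $O(k)$ with
\begin{equation}\label{eq:denominators}
 \abs{x_k-y_k}=p^{-\kappa/m^k},
\end{equation}
where $\kappa\neq0$ is a fixed rational number and $m$ is a fixed multiple of $p$.

Let $D_a$ be the residue class of $a\in\P^1(\overline{\mathbb F}_p)$. It contains at least $q$ preimages under $g$ of each point of $D_{\widetilde g(a)}$, counted with multiplicity. The preimages of a point of $\mathcal T$ are simple.

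\emph{Case 1: $\widetilde\alpha$ is not periodic for $\widetilde g$.} Choose $a_0=\widetilde\alpha,a_1,a_2,\ldots$ with $\widetilde g(a_{k+1})=a_k$. These points are distinct. For $k\geq1$ choose $x_k\neq y_k$ in $\mathcal T\cap D_{a_k}$, with $g(x_{k+1})=x_k$ and $g(y_{k+1})=y_k$. Put $s_k=\abs{x_k-y_k}$.

Write $g=\Phi(z^q)+E$, where $\Phi$ lifts $\phi$ and $E$ has Gauss norm $\norm E<1$. For all but finitely many $a$, and all $x,y\in D_a$, we have
\[
 \abs{\Phi(x^q)-\Phi(y^q)}=\abs{x^q-y^q},\qquad
 \abs{E(x)-E(y)}\leq\norm E\,\abs{x-y},
\]
and $\abs{x^q-y^q-(x-y)^q}\leq\abs p\,\abs{x-y}$. Put $\theta=\max(\norm E,\abs p)<1$. For large $k$ we get
\[
 s_k\leq\max(s_{k+1}^q,\theta s_{k+1}),\qquad
 \text{and}\quad s_k=s_{k+1}^q\ \text{ if }\ s_{k+1}^{q-1}>\theta.
\]
By the inequality, $s_k$ eventually increases to $1$. Hence $s_k=s_{k+1}^q$ for large $k$, which is \eqref{eq:denominators}.

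\emph{Case 2: $\widetilde\alpha$ is periodic for $\widetilde g$.} Then $D_{\widetilde\alpha}$ contains two points of $\mathcal T$. After an integral change of coordinate, it is the open unit disc and the two points are $0$ and $b$. Replace $g$ by an iterate so that $\widetilde g$ fixes $0$. The local degree $m$ of $\widetilde g$ at $0$ is a multiple of $p$. On some annulus $\mathcal A=\{r<\abs z<1\}$ we have $\abs{g(z)}=\abs z^m$, and $g(\mathcal A)\supseteq\mathcal A$. If $\mathcal A$ meets $\mathcal T$, successive preimages in $\mathcal A$ give \eqref{eq:denominators} with $y_k=0$.

Suppose that $\mathcal A$ misses $\mathcal T$. Then $\iter gk$ omits $0$ and $b$ on $\mathcal A$, so $h=b/\iter gk$ is analytic on $\mathcal A$ and $1-h$ has no zero there. Near the outer boundary we have $\abs h=\abs b\,\abs z^{-m^k}<1$. The absolute value of an analytic function without zeros on an annulus is a monomial in $\abs z$. Hence $\abs{1-h}=1$, and $\abs h\leq1$, on all of $\mathcal A$. But the Laurent coefficient of $z^{-m^k}$ in $h$ has absolute value $\abs b$. So $\abs b\leq r^{m^k}$ for every $k$, which is impossible.
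\end{proof}

\section{Central inertia elements and congruences}\label{sec:inertia}

Let $L/K$ be a Galois extension with group $G$. Let $I\subseteq G$ be the wild inertia group at $v\mid p$, and let $\mathcal N$ be the closed normal subgroup it generates. In this section we assume:
\begin{enumerate}
\item[\textup{(H)}] there is a continuous surjection $\pi\colon G\to U$ onto a uniform pro-$p$ group which is injective on $\mathcal N$.
\end{enumerate}
Then $I$ is a compact $p$-adic Lie group. Fix an open normal uniform subgroup $I_0$ of $I$, and put $I(k)=I_0^{p^k}$. For a finite Galois subextension $M/K$, let $I_M$ be the image of $I$ in $\Gal(M/K)$, and let $p^{m(M)}$ be its exponent. The group $I(m(M))$ acts trivially on $M$, so
\begin{equation}\label{eq:exponent}
 \#I_M\leq[I:I_0]\,p^{m(M)\dim I}.
\end{equation}

\begin{proposition}\label{prop:inertia}
For every $i\geq1$ there are a finite extension $K^{(i)}/K$ and a constant $\rho=\rho_i<1$ with the following property. Let $K'/K$ be a finite Galois extension containing $K^{(i)}$. Let $M\subseteq L$ be finite Galois over $K$, with $m=m(M)$ large in terms of $i$ and $K'$. Then, for every $\tau\in I$, the restriction of $\tau^{p^{m-i}}$ to $M$ extends to an element $\eta\in\Gal(MK'/K')$ such that:
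\begin{enumerate}
\item $\eta$ is central in $\Gal(MK'/K')$;
\item $\abs{\eta(x)-x}\leq\rho\abs x$ for every $x\in MK'$.
\end{enumerate}
\end{proposition}

It is essential below that $\rho$ depends on neither $M$ nor $K'$.

\begin{proof}
We may assume that $I$ is infinite. Lift $\tau$ to the wild inertia subgroup of $G_K$, and let $\eta$ be the restriction to $MK'$ of the $p^{m-i}$-th power of the lift. For large $m$ it is trivial on $K'$. The constants $c_0,\ldots,c_3$ below are nonnegative integers independent of $i$, $M$, $K'$ and $\tau$.

(1) Identify $\mathcal N$ with its image in $U$. Let $\mathfrak n\subseteq\mathfrak u$ be the saturation of the span of the logarithms of all conjugates of elements of $I$. It is an ideal, and $N=\exp\mathfrak n$ is a uniform group containing $\mathcal N$. Choose such conjugates $\tau_1,\ldots,\tau_s$ whose logarithms span a lattice containing $p^{c_0}\mathfrak n$.

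Let $V\subseteq\mathcal N$ be the closed subgroup generated by the $\tau_k^{p^m}$. It acts trivially on $M$. Assume $m>c_0$. By \eqref{eq:uniform} we have $VN^{p^{2m}}\supseteq N^{p^{m+c_0}}$. Since $N^{p^{2m}}$ lies in the Frattini subgroup of $N^{p^{m+c_0}}$, it follows that $V\supseteq N^{p^{m+c_0}}$.

Let $K^{(i)}$ be the fixed field of $\pi^{-1}(U^{p^{i+c_0}})$. For $g$ in this subgroup, $\Ad(\pi g)-1$ maps $\mathfrak n$ into $p^{i+c_0}\mathfrak n$. So it maps $p^{m-i}\log\tau$ into $p^{m+c_0}\mathfrak n$. The commutator of $g$ and $\tau^{p^{m-i}}$, an element of $\mathcal N$, therefore lies in $V$. This proves (1).

(2) Write $G^u$ for the ramification groups at $v$ in the upper numbering. For $u>0$ they lie in $I$, and $\pi$ maps them isomorphically onto those of $U$. Let $e$ be the absolute ramification index of $K_v$. Sen's theorem \cite{Sen72}, applied to the extension cut out by $\pi$, gives
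\[
 G^{ek+c_1}\subseteq I(k)\subseteq G^{ek-c_1}\qquad(k\text{ large}).
\]
We have $\tau^{p^{m-i}}\in I(m-i-c_2)$. With $u=e(m-i-c_2)-c_1$, it follows that
\[
 \tau^{p^{m-i}}\in G^u,\qquad G^{u-1}\subseteq I(m-i-c_3).
\]
Thus the image of $G^{u-1}$ in $\Gal(M/K)$ has order at most $b=p^{(i+c_3)\dim I}$.

Let $\Delta$ be the decomposition group of $MK'/K$. The upper numbering is compatible with quotients, so $\Delta^{u-1}$ acts trivially on $K'$ when $m$ is large. Hence $\#\Delta^{u-1}\leq b$ and $\eta\in\Delta^u$. In the lower numbering $\Delta^u=\Delta_w$, where
\[
 w=\int_0^u[\Delta^0:\Delta^y]\,dy\geq\frac{\#\Delta^0}{b}.
\]
For $x\neq0$, the valuation of $\eta(x)/x-1$, normalized for $MK'$, is at least $w$ \cite[Chapter~IV]{Ser79}. This proves (2) with $\rho=p^{-1/(eb)}$.
\end{proof}

The next lemma limits the number of automorphisms of a curve that can satisfy such a congruence. Its last step is a standard estimate for \'etale maps of $p$-adic discs, of the kind that goes back to Dwork and Robba.

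\begin{lemma}\label{lem:disc}
For each $\rho<1$ there is an integer $C(\rho)$ with the following property. Let $Y$ be a smooth projective curve over $\C_v$, let $\Gamma\subseteq\Aut(Y)$ be finite, and let $\xi\in Y^{\an}$ be a nonclassical point. Then at most $C(\rho)$ elements $\gamma\in\Gamma$ satisfy
\begin{equation}\label{eq:congruence}
 \abs{u\circ\gamma-u}_\xi\leq\rho\abs u_\xi\qquad(u\in\C_v(Y)).
\end{equation}
\end{lemma}
\begin{proof}
These elements fix $\xi$ and form a subgroup $N$. The inequality extends to the completed residue field at $\xi$, and so to germs of analytic functions. Fix $\rho'$ with $\rho<\rho'<1$. We claim that there is an $N$-stable open disc $D\subseteq Y^{\an}$, with a coordinate $T$ identifying it with the open unit disc, such that $N$ acts freely on its classical points and
\begin{equation}\label{eq:on-disc}
 \abs{T\circ\gamma-T}\leq\rho'\ \text{ on }D\qquad(\gamma\in N).
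\end{equation}
Only finitely many classical points have a nontrivial stabilizer. We use the local structure of $Y^{\an}$ given by semistable reduction.

If $\xi$ has type II, then $N$ acts trivially on the residue curve, and so fixes every direction at $\xi$. Choose $u$ with $\abs u_\xi=1$ whose reduction is a separating function. All but finitely many directions are open discs on which a translate of $u$ is a coordinate with image the unit disc. Choose one that contains no point with nontrivial stabilizer and no pole of any $u\circ\gamma-u$. The maximum principle gives \eqref{eq:on-disc}.

If $\xi$ has type III, it lies on the skeleton of an annulus with coordinate $u$. On a sufficiently thin subannulus around $\xi$, stabilizers of classical points are trivial and $\abs{u\circ\gamma/u-1}<\rho'$. Take a value $a$ of $u$ on this subannulus, and put $D=\{\abs{u-a}<\abs a\}$ and $T=u/a-1$.

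If $\xi$ has type IV, it lies in a disc with coordinate $u$, and $r=\inf_a\abs{u-a}_\xi>0$. Applying \eqref{eq:congruence} to $u-a$ gives $\abs{u\circ\gamma-u}_\xi\leq\rho r$. On a sufficiently small rational open disc $D$ containing $\xi$, stabilizers of classical points are trivial and $\abs{u\circ\gamma-u}<\rho'r$. The radius of $D$ exceeds $r$, so a rescaled translate of $u$ satisfies \eqref{eq:on-disc}. This proves the claim.

Put $n=\#N$ and $w=\prod_{\gamma\in N}T\circ\gamma=\sum_ka_kT^k$. By \eqref{eq:on-disc}, this series is integral and reduces to $T^n$. So $w$ takes each of its values on $D$ exactly $n$ times, with multiplicity. It is constant on $N$-orbits, and these have $n$ points. Hence $w'$ has no zero in $D$, and $\abs{a_1}\geq\abs{na_n}=\abs n\geq1/n$. On the other hand,
\[
 \abs{a_1}=\prod_{\gamma\neq1}\abs{T(\gamma(0))}\leq(\rho')^{n-1}.
\]
Thus $n(\rho')^{n-1}\geq1$, which bounds $n$.
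\end{proof}

\section{Postcritically finite maps with Galois groups of finite rank}\label{sec:pcf}

Let $\Omega$ be an algebraic closure of the rational function field $\Kbar(x)$. Fix $\varphi\in\Aut(\Omega/\Kbar)$ with $\varphi(x)=f(x)$. For a finite extension $M$ of $\Kbar(x)$ in $\Omega$, let $f^*M$ be the compositum $\varphi(M)\,\Kbar(x)$. It is the function field of a component of the pullback by $f$ of the corresponding cover. Call $M$ \emph{persistent} if there is a finite Galois extension $V/\Kbar(x)$ such that $M\subseteq(f^*)^jV$ for infinitely many $j$.

We first show that persistent extensions of a nonexceptional map have few symmetries. The argument draws on Pakovich's study of semiconjugate rational maps.

\begin{proposition}\label{prop:persistent}
Let $f$ be PCF and nonexceptional. There is a constant $c_f$ such that, for every persistent $M$ and every $j\geq0$,
\[
 \#\Aut\bigl(M/\Kbar(\iter fj(x))\bigr)\leq c_f.
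\]
\end{proposition}
\begin{proof}
Put $V_j=(f^*)^jV$. These are Galois extensions of $\Kbar(x)$ of nonincreasing degree, so the degree is constant for $j\geq j_1$. For such $j$, the operation $f^*$ is a bijection from the subextensions of $V_j$ to those of $V_{j+1}$. Let $E$ be the Galois closure of $M/\Kbar(x)$. For infinitely many $j$ we can write $E=(f^*)^{j-j_1}E_j$ with $E_j\subseteq V_{j_1}$. Two of the fields $E_j$ coincide, and therefore
\begin{equation}\label{eq:periodic-cover}
 (f^*)^sE=E\qquad\text{for some }s\geq1.
\end{equation}
Thus $\varphi^s$ defines an endomorphism $R_E$ of the curve $X$ of $E$, with $x\circ R_E=\iter fs\circ x$. By Lemma~\ref{lem:milnor}, $X$ has genus zero and $R_E$ is not conjugate to a power map.

Let $e(z)$ be the ramification index of $E$ over $z\in\P^1(\Kbar)$. By \eqref{eq:periodic-cover} and Abhyankar's lemma, every iterate $g$ of $\iter fs$ satisfies
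\begin{equation}\label{eq:abhyankar}
 e(z)=\frac{e(g(z))}{\gcd\bigl(e(g(z)),\deg_zg\bigr)}.
\end{equation}
A branch point outside $\mathcal P$ would have infinitely many branch points among its iterated preimages. So all branch points lie in $\mathcal P$. Choose $k_0$, depending only on $f$, such that $f^{-k_0}(b)\not\subseteq\mathcal P$ for every nonexceptional $b\in\mathcal P$. Preimages of points outside $\mathcal P$ are noncritical and lie outside $\mathcal P$. Hence \eqref{eq:abhyankar} gives $e(b)\leq d^{k_0}$ for every nonexceptional $b$.

Suppose that $[E:\Kbar(x)]>\max(60,2d^{k_0})$. Since $X$ has genus zero, the Galois group is cyclic or dihedral, and two points of $X$ have ramification index greater than $d^{k_0}$. They lie over exceptional points of $f$, so they are exceptional for $R_E$. Then $R_E$ is conjugate to a power map, a contradiction. Thus $E$ has bounded degree and is unramified outside $\mathcal P$. Consequently there are only finitely many persistent $M$, and we may fix one.

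The operation $(f^*)^s$ permutes the subextensions of $E$. After replacing $s$ by a multiple, we have $\varphi^s(M)\subseteq M$. By L\"uroth's theorem $M=\Kbar(w)$. Write $x=\theta(w)$ and $\varphi^s(w)=R(w)$, so that $\theta\circ R=\iter fs\circ\theta$. By Lemma~\ref{lem:milnor}, $R$ is not conjugate to a power map. By \cite[Theorem~1.3]{Pak20}, the group
\[
 \Sigma_\infty(R)=\{\sigma\in\Aut(\P^1):\iter Rk\circ\sigma=\iter Rk\text{ for some }k\geq1\}
\]
is then finite.

Let $H=\Aut(M/\Kbar(\iter fj(x)))$ and choose $k$ with $sk>j$. Then $H$ fixes $\theta(\iter Rk(w))$, so the $H$-orbit of $\iter Rk(w)$ has at most $\deg\theta$ elements. Its stabilizer lies in $\Sigma_\infty(R)$. Hence $\#H\leq\deg\theta\cdot\#\Sigma_\infty(R)$.
\end{proof}

\begin{proposition}\label{prop:symmetries}
Let $f$ be PCF, let $\alpha$ be regular, and suppose that $G(f,\alpha)$ has finite rank. There is a prime $p$ such that, for every $i\geq1$, some persistent extension has an automorphism of order $p^i$ over $\Kbar(\iter f{j_0}(x))$, for some $j_0$.
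\end{proposition}
\begin{proof}
By Lemma~\ref{lem:groups}(1), we may enlarge $K$ so that $G(f,\alpha)=\prod_\ell U_\ell$ with each $U_\ell$ uniform. Take $v\mid p$ from Proposition~\ref{prop:wild}. The wild inertia group $I$ lies in the normal subgroup $U_p$, so the projection to $U_p$ satisfies (H). Put $m_n=m(K_n)$. By Proposition~\ref{prop:wild} and \eqref{eq:exponent}, we have $m_n\geq c'n$ for large $n$, with $c'>0$. Fix $i$, and take $K^{(i)}$ and $\rho$ from Proposition~\ref{prop:inertia}.

\emph{Step 1: the curve.} Fix $j_0>i/c'$. There are infinitely many $n$ with $m_n-m_{n-j_0}\geq i$, and we consider only these. Choose $\tau_n\in I$ of order $p^{m_n}$ on $K_n$, and let $\eta_n$ be the restriction of $\tau_n^{p^{m_n-i}}$ to $K_n$. It has order $p^i$ and is trivial on $K_{n-j_0}$. Choose $P_n\in f^{-n}(\alpha)$ whose orbit under $\eta_n$ has $p^i$ elements. The tuples
\[
 w_n=(\eta_n^aP_n)_{a\in\Z/p^i\Z}
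\]
lie on the curve in $(\P^1)^{p^i}$ along which all coordinates have the same image under $\iter f{j_0}$. After passing to a subsequence, they lie on one irreducible component $C$. The coordinate functions $x_a$ on $C$ are nonconstant and pairwise distinct. Embed $M=\Kbar(C)$ in $\Omega$ so that $x_0=x$. We shall prove that $M$ is persistent and that $x_a\mapsto x_{a+1}$ defines an automorphism of $M$. This automorphism has order $p^i$ and fixes $\iter f{j_0}(x)$, as required.

\emph{Step 2: a deck transformation.} Fix $j\geq j_0$ and put $t=\iter fj(x)$. Let $Y$ be the smooth projective curve whose function field is the Galois closure of $\Kbar(x)/\Kbar(t)$ in $\Omega$, and let $\Gamma$ be the deck group of $t\colon Y\to\P^1$. The field $\Kbar(Y)$ is generated by the roots $z$ of $\iter fj(z)=t$, and the $x_a$ are among them. Choose $y_n\in Y(\Kbar)$ above $w_n$. Choose a finite Galois extension $K'/K$, containing $K^{(i)}$, over which $Y$, these roots and the elements of $\Gamma$ are defined.

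The values of the roots at $y_n$ lie in $f^{-n}(\alpha)$. The roots map $Y$ birationally onto its image, so $y_n\in Y(K_nK')$ for large $n$. Extend $\eta_n$ trivially on $K'$, as in Proposition~\ref{prop:inertia}. It fixes $t(y_n)\in f^{-(n-j)}(\alpha)$, so $\eta_ny_n\in\Gamma y_n$. After passing to a further subsequence, which may depend on $j$, there is $\gamma\in\Gamma$ with
\[
 \eta_ny_n=\gamma y_n\qquad\text{for all }n.
\]
Then $x_a(\gamma y_n)=\eta_n(x_a(y_n))=x_{a+1}(y_n)$ for infinitely many points $y_n$, and hence
\begin{equation}\label{eq:shift}
 x_a\circ\gamma=x_{a+1}.
\end{equation}
In particular $\gamma\neq1$, and $\gamma$ induces the desired automorphism of $M$.

\emph{Step 3: the conjugacy class of $\gamma$.} Let $u\in\Kbar(Y)^\times$, and enlarge $K'$ so that $u$ is defined over it. For large $n$ and $\sigma\in G_{K'}$, Proposition~\ref{prop:inertia}(1) gives
\[
 \eta_n(\sigma y_n)=\sigma(\eta_ny_n)=\sigma(\gamma y_n)=\gamma(\sigma y_n).
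\]
Apply Proposition~\ref{prop:inertia}(2) to $u(\sigma y_n)$. For large $n$, it shows that the whole orbit $G_{K'}\cdot y_n$ lies in the closed set
\[
 Z_u=\{\xi\in Y_{\C_v}^{\an}:\abs{u\circ\gamma/u-1}_\xi\leq\rho\}.
\]
The $y_n$ are distinct, and $\hh f(t(y_n))=d^{j-n}\hh f(\alpha)\to0$. So the support of the measure $\nu$ in \eqref{eq:measure} lies in $Z_u$. This holds for every $u$, with the same $\rho$.

A classical point lying in every $Z_u$ is fixed by $\gamma$. There are finitely many of these, and $\nu$ gives them no mass. So $\supp\nu$ contains a nonclassical point $\xi$. For $\delta\in\Gamma$ we also have $\delta^{-1}\xi\in\supp\nu$, because $\nu$ is $\Gamma$-invariant. The relation $\delta^{-1}\xi\in Z_{u\circ\delta}$ reads
\[
 \abs{u\circ(\delta\gamma\delta^{-1})-u}_\xi\leq\rho\abs u_\xi.
\]
By density this extends to all $u\in\C_v(Y)$. Lemma~\ref{lem:disc} shows that $\gamma$ has at most $C(\rho)$ conjugates in $\Gamma$. This bound is independent of $j$.

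\emph{Step 4: persistence.} Let $\Gamma_0$ be the kernel of the action of $\Gamma$ on the conjugacy class of $\gamma$. Its fixed field $F_j$ is a Galois extension of $\Kbar(t)$, of degree at most $C(\rho)!$ and unramified outside $t\in\mathcal P$. An element of $\Gamma_0$ commutes with $\gamma$. If it fixes $x$, then by \eqref{eq:shift} it fixes every $x_a$. Thus $M\subseteq F_j\,\Kbar(x)$.

Now let $j$ vary. The fields $\varphi^{-j}(F_j)$ are Galois extensions of $\Kbar(x)$ of bounded degree, unramified outside the finite set $\mathcal P$. There are only finitely many such extensions, so one of them, say $V$, occurs for infinitely many $j$. For these $j$ we have $M\subseteq\varphi^j(V)\,\Kbar(x)=(f^*)^jV$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:groups}(1) gives (iii)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is clear.

Assume (i). By Proposition~\ref{prop:reduction}, $f$ is PCF and $G(f,\alpha)$ has finite rank. This remains true after enlarging $K$ and replacing $\alpha$ by a regular point of its backward orbit. If $f$ were nonexceptional, Propositions~\ref{prop:persistent} and~\ref{prop:symmetries} would give $p^i\leq c_f$ for every $i$. This proves (iv).

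Assume (iv). There are a group $\mathbb G$, equal to $\mathbb G_m$ or an elliptic curve, an isogeny $a\colon\mathbb G\to\mathbb G$ of degree $d$, and a morphism $\theta\colon\mathbb G\to\P^1$ with
\begin{equation}\label{eq:uniformization}
 f\circ\theta=\theta\circ a,
\end{equation}
whose image is the set of nonexceptional points. To remove a translation part from $a$, one moves the origin to a fixed point. Let $\Lambda$ be the $\End(\mathbb G)$-module generated by the finite set $\theta^{-1}(\alpha)$. Enlarge $K$ so that these data and the points of $\Lambda$ are defined over it. Every point of $f^{-n}(\alpha)$ is $\theta(Q)$ with $a^nQ\in\Lambda$, and then $[d^n]Q\in\Lambda$. Put $T=\prod_{\ell\mid d}T_\ell\mathbb G$. The Galois group of the field generated by all such $Q$ is a subquotient of an extension of a closed subgroup of $\Aut(T)$ by a closed subgroup of $\Hom(\Lambda,T)$. It therefore has finite rank, and (iii) follows.
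\end{proof}

\section{Periodic points}\label{sec:periodic}

Here we insert the inertia elements of Section~\ref{sec:inertia} into the argument of \cite[Section~5]{FP26}. We use the chordal distance $\delta_v$ and the normalized absolute value $\norm H_v$ of a form, as defined there. Let $f$ be nonexceptional. After a finite extension of $K$, the following hold for all but finitely many places $v$.
\begin{enumerate}
\item[\textup{(a)}] Let $R$ have degree at least two and good reduction. Let $H$ be an integral form on $\P^1$ or $(\P^1)^2$ with nonzero reduction, and let $\rho<1$. No generic sequence whose $R$-canonical heights tend to zero satisfies $\norm H_v\leq\rho$ on all its conjugates over a fixed number field \cite[Lemma~3.2]{FP26}.
\item[\textup{(b)}] Every irreducible $(f,f)$-periodic curve that dominates both factors, other than the diagonal, has a parametrization $(u,w)$ by maps of good reduction with $\widetilde u\neq\widetilde w$. Both semiconjugate a map $R$ of good reduction to an iterate of $f$ \cite[Proposition~3.3 and proof of Proposition~3.4]{FP26}.
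\item[\textup{(c)}] Every iterate $g$ of $f$ has good separable reduction. There is an integral form $J_g$ with nonzero reduction such that $\norm{J_g}_v(P)\leq\rho$ whenever $P\neq Q$, $g(P)=g(Q)$ and $\delta_v(P,Q)\leq\rho<1$ \cite[Lemma~4.4]{FP26}.
\end{enumerate}

\begin{theorem}\label{thm:small}
Let $f$ be nonexceptional and let $L/K$ be admissible. For all but finitely many places $v$ there is $\varepsilon>0$ such that the fields $K(P)$, for $P\in\P^1(L)$ with $\hh f(P)<\varepsilon$, have bounded ramification indices above $v$.
\end{theorem}
\begin{proof}
We may enlarge $K$. Let $v\mid p$ lie outside $S$ and satisfy (a)--(c). Enlarge $K$ again so that $\varrho_p(G_K)$ is uniform. The inertia groups above $v$ are killed by every $\varrho_\ell$ with $\ell\neq p$. So they are pro-$p$, and $\varrho_p$ satisfies (H).

If the assertion fails, then by \eqref{eq:exponent} there are $P_n\in\P^1(L)$ with $\hh f(P_n)\to0$ and $m(M_n)\to\infty$, where $M_n$ is the Galois closure of $K(P_n)/K$. Apply Proposition~\ref{prop:inertia} with $i=1$, a fixed $K'$, and an element $\tau$ of maximal order on $M_n$. We obtain nontrivial central elements $\eta_n\in\Gal(M_nK'/K')$. Replace $P_n$ by a conjugate so that $Q_n=\eta_nP_n$ differs from $P_n$. Then $\hh f(Q_n)\to0$ and
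\begin{equation}\label{eq:close}
 \delta_v\bigl(\sigma\iter fk(P_n),\sigma\iter fk(Q_n)\bigr)\leq\rho
 \qquad(k\geq0,\ \sigma\in G_{K'}).
\end{equation}
We have $\delta_v=\norm H_v$ for $H=X_0Y_1-X_1Y_0$. By (a), the forward orbits of the pairs $(P_n,Q_n)$ contain no generic sequence of height tending to zero. By \cite[Lemma~2.2 and Remark~2.3]{FP26}, almost all of the pairs lie in a proper closed set whose curve components are $(f,f)$-preperiodic. Let $C$ be a component containing infinitely many of them. It dominates both factors, since $m(M_n)\to\infty$. Choose $g=\iter fk$, with $k\geq1$, such that $D=(g,g)(C)$ is periodic.

If $D$ is the diagonal, then \eqref{eq:close} and (c) give $\norm{J_g}_v(\sigma P_n)\leq\rho$ for all $\sigma\in G_{K'}$, contradicting (a). Otherwise, take $(u,w)$ and $R$ from (b), and lift the pairs $(g(P_n),g(Q_n))$ to points $t_n\in\P^1(\Kbar)$. Infinitely many $t_n$ are distinct, and $\hh R(t_n)\to0$. The pullback of $H$ by $(u,w)$ has nonzero reduction. By \eqref{eq:close}, its norm is at most $\rho$ on all conjugates of $t_n$ over a fixed number field. This again contradicts (a).
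\end{proof}

The following is a standard consequence of the theory of $p$-adic rotation domains \cite{Lub94,RL03}. We include the short proof.

\begin{lemma}\label{lem:rotation}
If $f$ has good separable reduction at $v\mid p$, then the fields $K(P)$, for $P\in\Per(f)$, have unbounded ramification indices above $v$.
\end{lemma}
\begin{proof}
The map $\widetilde f$ has infinitely many periodic points \cite[Theorem~5.1]{Fak03}, so it has a cycle without critical points. The multiplier of this cycle is a root of unity. Enlarge $K$, and choose an iterate $g$ and an integral coordinate such that $g(0)=0$ and $\widetilde g(z)=z+O(z^2)$.

Put $g_k=\iter g{p^k}$ and $\lambda_k=g_k'(0)$, and let $s_k<\infty$ be the order of vanishing of $\widetilde g_k(z)-z$ at $0$. Let $\Theta$ be the operator of composition with $\widetilde g_k$ on power series in characteristic $p$. The identity $\Theta^p-1=(\Theta-1)^p$ gives $s_{k+1}-1\geq p(s_k-1)$, so $s_{k+1}-s_k\to\infty$.

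The quotient $(g_{k+1}(z)-z)/(g_k(z)-z)$ is an integral power series with $s_{k+1}-s_k$ zeros in the open unit disc, all of them periodic. Its constant term is $1+\lambda_k+\cdots+\lambda_k^{p-1}$. This has absolute value $\abs p$ for large $k$, because $\lambda_k\to1$. Hence some zero $P$ satisfies $\abs p^{1/(s_{k+1}-s_k)}\leq\abs P<1$, and the ramification indices are unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Periodic points have canonical height zero. If $f$ is nonexceptional, Theorem~\ref{thm:small} and Lemma~\ref{lem:rotation} show that they do not all lie in an admissible extension.

If $f$ is exceptional, take a finite extension $K'/K$ over which the data in \eqref{eq:uniformization} and the exceptional points are defined. Every other periodic point lies in $\theta(\mathbb G_{\tors})$. Induce to $G_K$ the direct sum of the adelic Tate module of $\mathbb G$ and the trivial representation of $G_{K'}$. The result cuts out an admissible extension containing $K'(\mathbb G_{\tors})$.
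\end{proof}

\end{document}
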